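\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Loss of Lipschitz regularity in finite type]{Loss of Lipschitz regularity for the Cauchy--Riemann equations on domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the Heisenberg group, and on the strongly pseudoconvex domains modelled on it, the Cauchy--Riemann equations gain regularity in Lipschitz spaces and the Szeg\H o projection is bounded on $L^p$. It has long been asked whether this persists on all pseudoconvex domains of finite type. We show that it does not. On
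\[
\{(x,y,w)\in\C^3:\ |x|^{18}+|y^4-x^4|^2+|w|^2<1\}
\]
there is a H\"older continuous $\db$-closed $(0,1)$-form $g$ for which neither $\db u=g$ nor $\db_bu=g$ has a bounded solution. The Bergman and Szeg\H o projections of this domain are unbounded on $L^p$ for every $p\neq2$ and on every Lipschitz space. We also find the sharp substitute for the missing estimate. On every smoothly bounded domain in $\C^n$ defined by a sum of squares of holomorphic functions, $\db$ can be solved for $(0,q)$-forms with a loss of $(n-q-1)/2$ Lipschitz derivatives. For $q\le n-2$ no smaller loss suffices on this class.
\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg group $\mathbb H^{n-1}$ is the unit sphere of $\C^n$ with one point removed, and it is the model for every strongly pseudoconvex boundary. In that setting the Lipschitz regularity of the operators of complex analysis is well understood. The equation $\db u=g$ has a solution which gains half a derivative (Kerzman \cite{Ke}, Henkin and Romanov \cite{HR}). Folland and Stein \cite{FS} obtained the corresponding estimates for $\db_b$. Phong and Stein \cite{PS1} proved that the Bergman and Szeg\H o projections preserve $L^p$, $1<p<\infty$, and the Lipschitz spaces.

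Multi-parameter singular integrals entered the subject where the one-parameter theory proved too narrow. The $\db$-Neumann problem led Phong and Stein \cite{PS2} to compose kernels with different homogeneities. M\"uller, Ricci and Stein \cite{MRS} showed that the Marcinkiewicz multipliers of the Heisenberg group, of which the Szeg\H o projection is one, have flag kernels and are bounded on $L^p$. Flag and product kernels were then used to solve $\db_b$ on quadratic CR manifolds \cite{NRS} and on decoupled boundaries \cite{NS}. At the endpoint, Han, Han, Li and Tan \cite{HHLT} proved that flag singular integrals on the Heisenberg group are bounded on suitable flag Lipschitz spaces. Their paper is our starting point. In each of these cases a larger class of kernels restored the $L^p$ and Lipschitz estimates.

The natural goal of this line of work is the class of all pseudoconvex domains of finite type. There the $L^2$ theory is available, by the subelliptic estimates of Kohn \cite{Ko} and Catlin \cite{Ca}. Lipschitz estimates are known in $\C^2$ (\cite{FK}, \cite{Ch}, \cite{CNS}), for diagonalizable Levi forms \cite{FKM}, for comparable Levi eigenvalues \cite{Kg}, and for convex domains (\cite{DFF}, \cite{Cu}). The projections are bounded on $L^p$ in similar situations (\cite{NRSW}, \cite{McS}; see the survey \cite{Ze}). In the other direction, Sibony \cite{Si}, Forn\ae ss and Sibony \cite{FoS} and Berndtsson \cite{Be} constructed smooth pseudoconvex domains on which sup-norm or $L^p$ estimates fail. Barrett and \c Sahuto\u glu \cite{BS} showed that the Bergman projection of a worm domain can be unbounded on $L^p$. All of these examples have infinite type, and we know of no earlier example of finite type.

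This leaves the following question (see, for instance, \cite{Ra2}). Do the Lipschitz estimates of the Heisenberg group survive, in some form, on every pseudoconvex domain of finite type?

We answer it in the negative. The estimates already fail on
\begin{equation}\label{O0}
\Omega_0=\{(x,y,w)\in\C^3:\ |x|^{18}+|y^4-x^4|^2+|w|^2<1\},
\end{equation}
whose boundary is a finite branched cover of the compactified Heisenberg group. We then determine exactly how many derivatives can be lost on domains defined by sums of squares.

We first fix the spaces and the domains.

\begin{definition}
Let $\alpha>0$. A bounded continuous function on $\C^n$ belongs to $\Lip^\alpha$ if its differences of order $[\alpha]+1$ with increment $h$ are $O(|h|^\alpha)$. For $X=\overline\Omega$ or $X=b\Omega$, the space $\Lip^\alpha(X)$ consists of the restrictions of such functions. We put $\Lip^0=L^\infty$. A form belongs to one of these spaces if its coefficients do.
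\end{definition}

\begin{definition}
A bounded domain $\Omega\subset\C^n$ is a \emph{sum-of-squares domain} if there is a holomorphic map $\Phi:U\to\C^M$, defined on a neighbourhood $U$ of $\overline\Omega$, such that $\Omega=\{z\in U:|\Phi(z)|<1\}$ and $d|\Phi|^2\ne0$ on $b\Omega$. It is a \emph{covering domain} if $\Phi$ can be taken to be a proper polynomial map of $\C^n$ to itself.
\end{definition}

These are the bounded counterparts of Kohn's special domains \cite{Ko}. They are pseudoconvex and have real-analytic boundary. Hence they are of finite type and satisfy subelliptic estimates (\cite{DF}, \cite{Ko}). The domain $\Omega_0$ is a covering domain, with $\Phi=(x^9,y^4-x^4,w)$.

Equations are understood in the sense of distributions. In particular, for a $(0,q)$-form $g$, the equation $\db_bu=g$ means that
\[
\int_{b\Omega}g\wedge\varphi=(-1)^q\int_{b\Omega}u\wedge\db\varphi
\]
for all $(n,n-q-1)$-forms $\varphi$ that are smooth near $b\Omega$.

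We use three standard facts about Lipschitz spaces on smoothly bounded domains; compare \cite[Chapters V and VI]{St}.
\begin{enumerate}
\item[(L1)] If $\|F_k\|_{C^L(\overline\Omega)}\le C_Lk^L$ for all $L$ and $k$, then $\|F_k\|_{\Lip^\alpha}\lesssim k^\alpha$ and $\sum_\nu 2^{-\nu\alpha}F_{2^\nu}\in\Lip^\alpha(\overline\Omega)$.
\item[(L2)] Suppose $\Omega$ is invariant under the rotations $T_\theta$ of the last coordinate, and put $\widehat u_k=\frac1{2\pi}\int_0^{2\pi}e^{-ik\theta}T_\theta^*u\,d\theta$. Then $\|\widehat u_k\|_\infty\lesssim k^{-\beta}\|u\|_{\Lip^\beta}$ for $k\ge1$ and $\beta\ge0$, on $\overline\Omega$ and on $b\Omega$.
\item[(L3)] If $u\in C^\infty(\Omega)$ and $|\nabla^Lu|\lesssim\dist(\cdot,b\Omega)^{\gamma-L}$ for an integer $L>\gamma>0$, then $u\in\Lip^\gamma(\overline\Omega)$.
\end{enumerate}

Our first theorem bounds the loss from above.

\begin{theorem}\label{upper}
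Let $\Omega\subset\C^n$ be a sum-of-squares domain and let $1\le q\le n-1$. Suppose that $\alpha>(n-q-1)/2$ is not an integer. Then for every $\db$-closed $(0,q)$-form $g\in\Lip^\alpha(\overline\Omega)$ the equation $\db u=g$ has a solution
\[
u\in\Lip^{\alpha-(n-q-1)/2}(\overline\Omega),
\]
which depends linearly and continuously on $g$.
\end{theorem}

The second theorem concerns the two projections. It shows that no class of singular integrals which is bounded on $L^p$ for some $p\ne2$, whether of flag type, of product type or of any other kind, can contain the Szeg\H o projections of all boundaries of finite type.

\begin{theorem}\label{proj}
Let $\Pi$ be the Bergman projection of $\Omega_0$, or the Szeg\H o projection of $b\Omega_0$ with respect to surface measure. Then $\Pi$ is unbounded on $L^p$ for every $p\in(1,\infty)\setminus\{2\}$. If $\alpha>0$, $\beta\ge0$ and $\beta>\alpha-5/36$, then $\Pi$ does not map $\Lip^\alpha$ into $\Lip^\beta$.
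\end{theorem}

Our main theorem says that the failure cannot be repaired by choosing a different solution, and that the exponent in Theorem \ref{upper} is optimal.

\begin{theorem}\label{main}
Let $n\ge3$ and $1\le q\le n-2$.
\begin{enumerate}
\item[(i)] Let $0<\sigma<(n-q-1)/2$. There is a covering domain $\Omega\subset\C^n$ with the following property. For every $\alpha>0$ there is a $\db$-closed $(0,q)$-form $g\in\Lip^\alpha(\overline\Omega)$ such that neither $\db u=g$ on $\Omega$ nor $\db_bu=g$ on $b\Omega$ has a solution in $\Lip^{\max(\alpha-\sigma,0)}$. If $n=3$ and $\sigma<1/72$, one can take $\Omega=\Omega_0$.
\item[(ii)] Let $2<p<\infty$. There are a covering domain $\Omega\subset\C^n$ and a $\db$-closed $(0,q)$-form $g\in L^p(\Omega)$ such that $\db u=g$ has no solution in $L^p(\Omega)$.
\end{enumerate}
\end{theorem}

It follows that, for $q\le n-2$, the least loss valid on all sum-of-squares domains in $\C^n$ is exactly $(n-q-1)/2$. It also follows that no fixed finite smoothness of the data guarantees a bounded solution. For each $L$ there is a bounded real-analytic pseudoconvex domain in $\C^{2L+3}$ carrying a $\db$-closed $(0,1)$-form of class $C^L(\overline\Omega)$ with no bounded primitive.

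Sup-norm and H\"older estimates on all bounded real-analytic pseudoconvex domains in $\C^3$ are asserted in \cite{GSS}. As we understand that statement, $\Omega_0$ is a counterexample to it. We have not located the source of the discrepancy. We therefore give at once a short and complete proof that the sup-norm estimate fails on $\Omega_0$.

Let $k\ge2$, $r=k^{-1/8}$ and $R=k^{-1/18}$. Let $\phi\ge0$ be smooth, supported in the unit disc, and of integral one. The form
\[
g_k=r^{-3}w^ky^3\phi(x/r)\,d\bar x
\]
is $\db$-closed. It is bounded on $\Omega_0$ uniformly in $k$, because $|x|\le r$ on its support and $|w|^k\le\exp(-\frac12|(y/r)^4-(x/r)^4|^2)$.

Suppose that $\db u=g_k$. Then $u$ is smooth in $\Omega_0$ and holomorphic in $y$. Put $w_k=1-1/k$. The four discs $\{(x,i^\ell x,w_k):|x|\le R\}$ lie in $\Omega_0$, so we can define
\[
v(x)=\frac14\sum_{\ell=0}^3\frac{u(x,i^\ell x,w_k)}{(i^\ell x)^3},\qquad 0<|x|\le R .
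\]
Near $x=0$ this equals $\frac1{2\pi i}\oint_{|y|=\varepsilon}u(x,y,w_k)(y^4-x^4)^{-1}dy$. So $v$ is smooth on the whole disc, and $\partial v/\partial\bar x=r^{-3}w_k^k\phi(x/r)$. By Green's theorem,
\[
\frac1{4r}\le\frac{w_k^k}{r}=\Big|\frac1{2i}\oint_{|x|=R}v\,dx\Big|\le\frac{\pi}{R^2}\sup_{\Omega_0}|u| .
\]
Thus every solution satisfies $\sup|u|\ge k^{1/72}/(4\pi)$.

Several ingredients come from earlier work. Forms carrying a factor $w^k$ on Hartogs domains were used in \cite{Si} and \cite{Be}. Testing a solution on the boundaries of analytic discs goes back to Stein's example in \cite{Ke}. Singular varieties were used by Diederich and Mazzilli \cite{DM} to obstruct the extension of holomorphic functions in domains of finite type. Testing a projection against a single monomial is a familiar device; see \cite{Ze}. The solution formula in Section 2 is of the kind introduced by Lieb and Range \cite{LR} and developed by Gong \cite{Go}.

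We do not know whether Theorem \ref{upper} holds on all domains of finite type, or whether a larger loss can occur there.

\section{Proof of Theorem \ref{upper}}

Put $c=n-q-1$ and $\varrho=|\Phi|^2-1$. After shrinking $U$ we can choose $\varrho_0>0$ so that $U'=\{\varrho<2\varrho_0\}$ is relatively compact in $U$, $d\varrho\neq0$ where $0\le\varrho\le2\varrho_0$, and $|\varrho|\sim\dist(\cdot,b\Omega)$ on $U'$. Write $\Gamma=\{0\le\varrho\le\varrho_0\}$. Throughout this section $\zeta\in\Gamma$ and $z\in\Omega$.

We first construct a support function. The set $U'$ is pseudoconvex, so Hefer's lemma \cite{Ra1} gives holomorphic functions $h_{il}$ on $U'\times U'$ with
\[
\Phi_i(\zeta)-\Phi_i(z)=\sum_lh_{il}(\zeta,z)(\zeta_l-z_l).
\]
Let $Z$ be a smooth $(1,0)$ vector field near $\Gamma$ with $Z\varrho=1$. Define
\[
A=\Phi-\varrho\,Z\Phi,\qquad Q=\sum_{i,l}\overline{A_i(\zeta)}\,h_{il}(\zeta,z)\,d\zeta_l,\qquad S=\langle D,A(\zeta)\rangle ,
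\]
where $D=\Phi(\zeta)-\Phi(z)$. The term $\varrho\,Z\Phi$ serves to remove the normal component of $\partial A$.

For $S_0=\langle D,\Phi(\zeta)\rangle$ we have $2\Re S_0=\varrho(\zeta)+|\varrho(z)|+|D|^2$. Moreover,
\[
|S-S_0|\le C\varrho(\zeta)|D|\le\tfrac14\big(\varrho(\zeta)+|D|^2\big)
\]
once $\varrho_0$ is small. Since $\langle D,\Phi(z)\rangle=S_0-|D|^2$, it follows that
\begin{equation}\label{S}
\varrho(\zeta)+|\varrho(z)|+|D|^2+|\langle D,\Phi(z)\rangle|\lesssim|S|\lesssim|\zeta-z| .
\end{equation}

Next we extend $g$. Apply the Whitney extension operator \cite[Chapter VI]{St} and multiply by a cutoff function. This gives $\tilde g\in\Lip^\alpha(\C^n)$, compactly supported in $\{\varrho<\varrho_0\}$ and equal to $g$ on $\overline\Omega$. The current $G=\db\tilde g$ is an integrable form which vanishes on $\Omega$, and
\begin{equation}\label{G}
|G|\lesssim\|g\|_{\Lip^\alpha}\,\varrho^{\alpha-1}\quad\text{on }\Gamma .
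\end{equation}
For $\alpha>1$ this follows from Taylor's formula, because $G\in\Lip^{\alpha-1}$ vanishes on $\overline\Omega$. For $\alpha<1$ it is the gradient bound for the Whitney extension. In that case $G$ has no part carried by $b\Omega$. Indeed, the mollification of $G$ at scale $\varepsilon$ is $O(\varepsilon^{\alpha-1})$, so its $L^1$ norm on the $2\varepsilon$-neighbourhood of $b\Omega$ tends to zero.

Let $\omega=\sum_l(\bar\zeta_l-\bar z_l)\,d\zeta_l$, and let $\db$ act in both variables. Consider the kernels
\[
B=\frac{\omega\wedge(\db\omega)^{n-1}}{(2\pi i)^n|\zeta-z|^{2n}},\qquad
K=\sum_{j=0}^{n-2}\frac{\omega\wedge Q\wedge(\db\omega)^{n-2-j}\wedge(\db Q)^j}{(2\pi i)^n|\zeta-z|^{2(n-1-j)}S^{j+1}} .
\]
A subscript will denote the degree in $d\bar z$. Koppelman's identity \cite[Section 11.1]{CS} states that
\[
\pm\db K=B-(2\pi i)^{-n}S^{-n}Q\wedge(\db Q)^{n-1}.
\]
The last term contains no $d\bar z$, since $Q$ is holomorphic in $z$. Therefore $B_q=\pm\db_\zeta K_q\pm\db_zK_{q-1}$.

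The Bochner--Martinelli--Koppelman formula gives
\[
\tilde g=\pm\db\int\tilde g\wedge B_{q-1}\pm\int G\wedge B_q .
\]
For $z\in\Omega$ the form $K(\cdot,z)$ is smooth near $\Gamma$, by \eqref{S}. Since $G$ is closed and compactly supported, $\int G\wedge\db_\zeta K_q=0$. Hence $g=\db(\pm u_1\pm u_2)$ in $\Omega$, where
\[
u_1=\int\tilde g\wedge B_{q-1},\qquad u_2=\int_\Gamma G\wedge K_{q-1}.
\]
The coefficients of $u_1$ are combinations of first derivatives of Newtonian potentials of the coefficients of $\tilde g$. So $u_1\in\Lip^{\alpha+1}(\overline\Omega)$, and it remains to estimate $u_2$.

Only the terms with $j\le c$ contribute to $K_{q-1}$, because this kernel has degree $c$ in $d\bar\zeta$. We have
\[
\db Q=\sum_{i,l}h_{il}\,\overline{\partial A_i}\wedge d\zeta_l ,
\]
and the forms $\partial A_i$ do not depend on $z$. Put
\[
W_j(\zeta)^2=\sum_{i_1<\dots<i_j}|\partial A_{i_1}\wedge\dots\wedge\partial A_{i_j}|^2,\qquad W_0=1 .
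\]
By the last inequality in \eqref{S}, each derivative in $z$ costs at most a factor $C/|S|$. Thus
\begin{equation}\label{K}
|\nabla_z^LK_{q-1}|\lesssim\sum_{j=0}^c\frac{W_j(\zeta)}{|S|^{j+1+L}\,|\zeta-z|^{2n-2j-3}} .
\end{equation}

Fix $z$ and let $E_\delta=\{\zeta\in\Gamma:|S|\le\delta\}$. We claim that there is $\delta_0>0$, independent of $z$, such that
\begin{equation}\label{claim}
\int_{E_\delta}\frac{\varrho^{\alpha-1}W_j}{|\zeta-z|^{2n-2j-3}}\,dV(\zeta)\lesssim\delta^{\alpha+1+j/2}
\qquad(0<\delta\le\delta_0,\ 0\le j\le c).
\end{equation}

To prove the claim we may assume that $E_\delta$ is not empty, so that $|\varrho(z)|\lesssim\delta$. The quantities $S$ and $W_j$ are unchanged when $\Phi$ is composed with a unitary map of $\C^M$. We may therefore assume that $\Phi(z)=(\lambda,0,\dots,0)$ with $\frac12\le\lambda<1$. By \eqref{S}, on $E_\delta$ we have
\begin{equation}\label{box}
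0\le\varrho\lesssim\delta,\qquad|\Phi_1-\lambda|\lesssim\delta,\qquad|\Phi_i|\lesssim\delta^{1/2}\quad(i\ge2).
\end{equation}
Consequently
\[
\partial\varrho=\sum_i\overline{\Phi_i}\,d\Phi_i=\lambda\,d\Phi_1+O(\delta^{1/2}),\qquad \lambda Z\Phi_1=1+O(\delta^{1/2}).
\]
It follows that, on $E_\delta$,
\[
\partial A_i=d\Phi_i-(Z\Phi_i)\,\partial\varrho+O(\delta)=\eta_i+O(\delta^{1/2}),
\qquad\eta_i=d\Phi_i-\frac{Z\Phi_i}{Z\Phi_1}\,d\Phi_1 .
\]
Here $\eta_1=0$ and $\eta_i(Z)=0$. For $I\subset\{2,\dots,M\}$ write $d\Phi_I$ and $\eta_I$ for the corresponding wedge products. Contracting $d\Phi_1\wedge d\Phi_I=d\Phi_1\wedge\eta_I$ with $Z$ gives $(Z\Phi_1)\eta_I$. Hence
\begin{equation}\label{W}
W_j\lesssim\sum_{l=0}^j\delta^{(j-l)/2}V_l\quad\text{on }E_\delta,\qquad
V_l=\sum_{|I|=l}|d\Phi_1\wedge d\Phi_I| .
\end{equation}

Let $E_{\delta,t}=E_\delta\cap\{|\zeta-z|\le t\}$. We need two estimates on this set.

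First, $|d\varrho\wedge d\Im\Phi_1|\gtrsim1$ on $E_\delta$. So $E_\delta$ is covered by a bounded number of balls of fixed radius, on each of which $\varrho$, $\Im\Phi_1$ and $2n-2$ of the real coordinates form a chart with uniform bounds. Together with \eqref{box} this yields
\begin{equation}\label{vol}
\int_{E_{\delta,t}}\varrho^{a}\,dV\lesssim\delta^{a+2}t^{2n-2},\qquad a>-1 .
\end{equation}

Second, each coefficient of $d\Phi_1\wedge d\Phi_I$, $|I|=l$, is the Jacobian of the map $(\Phi_1,\Phi_I)$ with respect to $l+1$ of the variables. Freeze the other $n-l-1$ variables. The number of isolated points of $\Gamma$ in a fibre of the resulting map is bounded independently of the fibre, the frozen variables and the unitary map. For polynomial $\Phi$ this is B\'ezout's theorem. In general it follows from Gabrielov's theorem that the fibres of a relatively compact subanalytic family have a bounded number of connected components \cite[Theorem 3.14]{BM}. By \eqref{box}, the image of $E_\delta$ has volume $O(\delta^{2+l})$. We apply the change of variables formula and then integrate in the frozen variables. This gives
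\begin{equation}\label{jac}
\int_{E_{\delta,t}}V_l^2\,dV\lesssim\delta^{2+l}t^{2(n-l-1)} .
\end{equation}

We deduce that, for $0\le l\le c$,
\[
\int_{E_{\delta,t}}\varrho^{\alpha-1}V_l\,dV\lesssim\delta^{\alpha+1+l/2}\,t^{2n-2-l}.
\]
For $l=0$ this is \eqref{vol}. If $l\ge1$, then $c\ge1$ and $\alpha>1/2$. The estimate then follows from \eqref{jac}, \eqref{vol} with $a=2\alpha-2$, and the Cauchy--Schwarz inequality.

By \eqref{W}, the part of the integral in \eqref{claim} where $t/2<|\zeta-z|\le t$ is therefore at most
\[
C\delta^{\alpha+1+j/2}\sum_{l\le j}t^{2j+1-l}.
\]
All the exponents of $t$ are positive. Summing over dyadic $t\lesssim1$ proves the claim.

Now let $L=[\alpha]+1$. Where $|S|\ge\delta_0/2$, the kernel in \eqref{K} is bounded. We divide the rest of $\Gamma$ into the sets $E_\delta\setminus E_{\delta/2}$ with $\delta$ dyadic. These are empty unless $\delta\gtrsim|\varrho(z)|$. From \eqref{G}, \eqref{K} and \eqref{claim} we obtain
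\[
|\nabla^Lu_2(z)|\lesssim\|g\|_{\Lip^\alpha}\Big(1+\sum_{j=0}^c\ \sum_{|\varrho(z)|\lesssim\delta\le\delta_0}\delta^{\alpha-j/2-L}\Big)
\lesssim\|g\|_{\Lip^\alpha}|\varrho(z)|^{\alpha-c/2-L}.
\]
On compact subsets of $\Omega$ all derivatives of $u_2$ are $O(\|g\|_{\Lip^\alpha})$. Thus (L3) shows that $u_2\in\Lip^{\alpha-c/2}(\overline\Omega)$, with the required bound. This proves Theorem \ref{upper}.\qed

\section{Proof of Theorem \ref{proj}}

Write $z=(x,y)$ and $P(z)=|x|^{18}+|y^4-x^4|^2$. For large $k$ put $r=k^{-1/8}$ and $R=k^{-1/18}$, so that $R/r=k^{5/72}$. Let $\mu$ be volume measure on $\Omega_0$ or surface measure on $b\Omega_0$. Put $m_k=1/k$ in the first case and $m_k=1$ in the second.

We first integrate out $w$. Let $a=a(z)\ge0$, and fix $p\ge2$ and $C_0>0$. We have
\[
\int_{\Omega_0}a|w|^{pk}\,dV=\frac{2\pi}{pk+2}\int_{P<1}a\,(1-P)^{pk/2+1}\,dV(z).
\]
Since the gradient of $P+|w|^2$ has size about one on $b\Omega_0$, the coarea formula gives
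\[
\int_{b\Omega_0}a|w|^{pk}\,dS\sim\int_{P<1}a\,(1-P)^{pk/2}\,dV(z).
\]
In both cases, for large $k$,
\begin{equation}\label{mu}
m_k\int_{P\le C_0/k}a\,dV\lesssim\int a|w|^{pk}\,d\mu\lesssim m_k\int_{P<1}a\,e^{-kP}\,dV .
\end{equation}

The unitary maps $(x,y,w)\mapsto(e^{is}x,e^{is}i^\ell y,e^{i\theta}w)$ preserve $\Omega_0$ and $\mu$, so they commute with $\Pi$. Under these maps the monomial $e_k=x^2w^k$ is multiplied by $e^{2is+ik\theta}$. Taylor expansion at the origin shows that every holomorphic function with this property is a multiple of $e_k$.

Choose a smooth function $0\le\phi\le1$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and set
\[
F_k=\phi(|z|/r)\,e_k .
\]
Since $F_k$ transforms in the same way as $e_k$, we have
\[
\Pi F_k=\gamma_ke_k,\qquad\gamma_k=\langle F_k,e_k\rangle/\|e_k\|_2^2 .
\]

We claim that $\gamma_k\gtrsim1/\log k$. Since $P\le5/k$ for $|z|\le r$, \eqref{mu} gives $\langle F_k,e_k\rangle\gtrsim m_kr^8$. The substitution $\eta=(y/r)^4$ yields
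\[
\int_{\C}e^{-k|y^4-x^4|^2}\,dV(y)=\frac{r^2}4\int_\C e^{-|\eta-(x/r)^4|^2}|\eta|^{-3/2}\,dV(\eta)\lesssim r^2(1+|x|/r)^{-6}.
\]
Hence
\[
\|e_k\|_2^2\lesssim m_kr^2\int_{|x|<1}|x|^4(1+|x|/r)^{-6}\,dV(x)\lesssim m_kr^8\log k,
\]
and the claim follows.

Let $2<p<\infty$. By \eqref{mu}, $\|F_k\|_p^p\lesssim m_kr^{2p+4}$. On the set where $R/2\le|x|\le R$ and $|y-x|\le r^4/R^3$ we have $P\lesssim1/k$. This set has volume about $r^8/R^4$. Therefore $\|e_k\|_p^p\gtrsim m_kR^{2p-4}r^8$, and
\[
\frac{\|\Pi F_k\|_p}{\|F_k\|_p}\gtrsim\frac{(R/r)^{2-4/p}}{\log k}\longrightarrow\infty .
\]
The range $1<p<2$ follows because $\Pi$ is self-adjoint.

Finally, $\|F_k\|_{C^L(\overline\Omega_0)}\lesssim r^2k^L$, so (L1) gives $\|F_k\|_{\Lip^\alpha}\lesssim r^2k^\alpha$. The point $(R,R,\sqrt{1-1/k})$ lies on $b\Omega_0$, and there $|e_k|\gtrsim R^2$. By (L2), $\|e_k\|_{\Lip^\beta}\gtrsim R^2k^\beta$. Thus
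\[
\frac{\|\Pi F_k\|_{\Lip^\beta}}{\|F_k\|_{\Lip^\alpha}}\gtrsim\frac{k^{\beta-\alpha+5/36}}{\log k}\longrightarrow\infty .
\]
By the closed graph theorem, $\Pi$ does not map $\Lip^\alpha$ into $\Lip^\beta$. This proves Theorem \ref{proj}.\qed

\section{Proof of Theorem \ref{main}}

Let $c=n-q-1\ge1$. We write the points of $\C^n$ as $(z,w)$, with $z=(x,y)\in\C^q\times\C^c$ and $w\in\C$. Fix integers $N>m\ge2$. Choose a $c\times q$ matrix $(a_{il})$ such that every $c\times c$ minor of $H=(-a_{il}\,|\,I_c)$ is nonzero; a generic matrix has this property. Define
\[
f_i(z)=y_i^m-\sum_{l=1}^qa_{il}x_l^m\quad(1\le i\le c),\qquad P(z)=|f(z)|^2+\sum_{l=1}^q|x_l|^{2N},
\]
and
\[
\Omega=\{P(z)+|w|^2<1\}.
\]
The components of $\Phi=(x_1^N,\dots,x_q^N,f,w)$ are homogeneous of positive degree and have no common zero other than the origin. So $\Phi$ is proper, and $|\Phi|^2$ has positive radial derivative away from the origin. Hence $\Omega$ is a star-shaped covering domain. For $n=3$, $m=4$, $N=9$ and $a_{11}=1$, it is $\Omega_0$.

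We observe that $f$ is a submersion at each point $z\ne0$ with $f(z)=0$. Indeed, $(z_1^m,\dots,z_{n-1}^m)$ is then a nonzero vector in the kernel of $H$, so it has more than $c$ nonzero entries. The Jacobian matrix $H\operatorname{diag}(mz_l^{m-1})$ therefore has rank $c$.

For large $k$ we put
\[
r=k^{-1/(2m)},\qquad R=k^{-1/(2N)},\qquad J=c(m-1),
\]
and we let
\[
Y=\det(\partial f/\partial y)=m^c(y_1\cdots y_c)^{m-1}.
\]
Note that $r/R\to0$. The symbols $d\bar x$, $d\bar y$, $d\bar f$ and $dz$ denote the wedge products of the differentials of all the components.

We begin with the data. Let $\phi\ge0$ be a nonzero smooth function supported in the unit ball of $\C^q$, and let
\[
g_k=r^{-J}w^k\,Y(y)\,\phi(x/r)\,d\bar x .
\]
This $(0,q)$-form is $\db$-closed, since it has top degree in $d\bar x$ and its coefficient is holomorphic in $(y,w)$. On $\overline\Omega$ we have
\[
|w|^2\le e^{-P}\le\exp(-|f(z/r)|^2/k).
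\]
When $|x|\le r$, we also have $|y/r|^{2m}\lesssim1+|f(z/r)|^2$. So the factor $w^k$ makes every derivative of $g_k$ decay rapidly in $|y|/r$. Each derivative costs at most a factor $Ck$, because $1/r\le k$. Integration in $w$ contributes a factor $O(1/k)$. Therefore
\begin{equation}\label{gk}
\|g_k\|_{C^L(\overline\Omega)}\lesssim_Lk^L,\qquad\|g_k\|_{L^p(\Omega)}\lesssim(r^{2n-2}/k)^{1/p}.
\end{equation}

Next we construct the test forms. Choose $\chi\in C_c^\infty(\C^q)$ and $\psi\in C_c^\infty(\C^c)$, both supported in balls of radius $1/2$ about the origin, with $\chi=1$ near the origin and $\int\psi=1$. Choose $\kappa\in C_c^\infty((1,2))$ with $\int\kappa=1$. Set
\begin{align*}
\varphi_k&=\chi(x/R)\,r^{-2mc}\,\psi(f/r^m)\,w^{-k-1}\,d\bar f\wedge dz\wedge dw,\\
\Theta_k&=k\,\kappa\big(k(1-|w|^2)\big)\,\varphi_k\wedge w\,d\bar w .
\end{align*}
On the support of $\varphi_k$ we have $P\le1/(2k)$. It follows that $\Theta_k$ is a smooth $(n,n-q)$-form with compact support in $\Omega$, and that $\varphi_k$ is an $(n,n-q-1)$-form which is smooth near $b\Omega$. Moreover, $|w|^{-k-1}\lesssim1$ on the support of $\Theta_k$ and on $b\Omega\cap\operatorname{supp}\varphi_k$. Under rotation of $w$,
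\begin{equation}\label{rot}
T_\theta^*\varphi_k=e^{-ik\theta}\varphi_k,\qquad T_\theta^*\Theta_k=e^{-ik\theta}\Theta_k .
\end{equation}

We claim that, for large $k$,
\begin{equation}\label{pair}
\Big|\int_\Omega g_k\wedge\Theta_k\Big|\sim\Big|\int_{b\Omega}g_k\wedge\varphi_k\Big|\sim r^{2q-J},
\end{equation}
and that both integrals vanish if $g_k$ is replaced by $g_{k'}$ with $k'\ne k$.

The vanishing follows from \eqref{rot}, since $T_\theta^*g_{k'}=e^{ik'\theta}g_{k'}$. To prove \eqref{pair}, note that $d\bar x\wedge d\bar f=\overline Y\,d\bar x\wedge d\bar y$. For fixed $x$ the map $y\mapsto f(x,y)$ has degree $m^c$ and real Jacobian $|Y|^2$. Hence
\[
\int_{\C^c}|Y|^2\,r^{-2mc}\,\psi(f/r^m)\,dV(y)=m^c .
\]
Also $\chi(x/R)=1$ on the support of $\phi(x/r)$, so the integral in $x$ is $r^{2q}\int\phi$. In the first integral of \eqref{pair}, the variable $w$ contributes $\int k\kappa(k(1-|w|^2))\,dV(w)=\pi$. In the second, we use $z$ and $\theta=\arg w$ as coordinates on $b\Omega$. The other factors already have full degree in $dz$ and $d\bar z$, so $dw/w$ may be replaced by $i\,d\theta$, which contributes $2\pi i$. This proves the claim.

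The main point is that $\db\varphi_k$ and $\db\Theta_k$ are supported far from the support of $g_k$. The forms $\psi(f/r^m)\,d\bar f$ and $\kappa(k(1-|w|^2))\,w\,d\bar w$ are $\db$-closed. So only $\chi(x/R)$ is differentiated, and both derivatives are supported over the set
\[
E=\{z:\ c_0R\le|x|\le R,\ |f(z)|\le r^m\},
\]
where $c_0>0$ depends only on $\chi$.

On $E$ we have $|z|\lesssim R$, and hence $|d\bar f|\lesssim R^J$. The set $R^{-1}E$ is given by $c_0\le|x|\le1$ and $|f|\le(r/R)^m$. For large $k$ it lies in a fixed compact set on which $f$ is a submersion. Thus
\[
|E|\lesssim v_k:=R^{2n-2}(r/R)^{2mc}=R^{2q-2J}r^{2mc}.
\]
On $b\Omega$ we have
\[
|\db\varphi_k|\lesssim R^{J-1}r^{-2mc}=R^{2q-1-J}/v_k ,
\]
and this form is supported on a set of surface measure $O(v_k)$. The form $\db\Theta_k$ is bounded by $k$ times the same quantity, and is supported on a set of volume $O(v_k/k)$. Consequently, for $1<p\le\infty$,
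\begin{equation}\label{test}
\|\db\varphi_k\|_{L^1(b\Omega)}\lesssim R^{2q-1-J},\qquad
\|\db\Theta_k\|_{L^{p'}(\Omega)}\lesssim R^{2q-1-J}(v_k/k)^{-1/p}.
\end{equation}

We define $\sigma_p$ by
\[
\sigma_p=\Big(J+1-2q-\frac{2(J-q)}p\Big)\Big(\frac1{2m}-\frac1{2N}\Big)-\frac1{2m},
\]
so that
\[
k^{\sigma_p}=r\,(R/r)^{J+1-2q-2(J-q)/p}.
\]
If $N=m^2$ and $m\to\infty$, then
\begin{equation}\label{lim}
\sigma_p\longrightarrow c\,\Big(\frac12-\frac1p\Big).
\end{equation}
For $\Omega_0$ we have $\sigma_\infty=1/72$. Note that $\sigma_2<0$ in all cases, in agreement with the $L^2$ theory.

We now prove (i). By \eqref{lim} we can choose $m$ and $N$ so that $\sigma_\infty>\sigma$. Given $\alpha>0$, let
\[
g=\sum_kk^{-\alpha}g_k ,
\]
where $k$ runs over the large powers of $2$. This form is $\db$-closed, and it belongs to $\Lip^\alpha(\overline\Omega)$ by \eqref{gk} and (L1).

Let $\beta=\max(\alpha-\sigma,0)$, and suppose that $u\in\Lip^\beta$ solves $\db u=g$ in $\Omega$. By \eqref{pair} and \eqref{rot},
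\[
k^{-\alpha}r^{2q-J}\sim\Big|\int_\Omega g\wedge\Theta_k\Big|=\Big|\int_\Omega u\wedge\db\Theta_k\Big|=\Big|\int_\Omega\widehat u_k\wedge\db\Theta_k\Big| .
\]
By (L2) and \eqref{test} with $p=\infty$, the right side is at most $Ck^{-\beta}R^{2q-1-J}\|u\|_{\Lip^\beta}$. Hence
\[
\|u\|_{\Lip^\beta}\gtrsim k^{\beta-\alpha+\sigma_\infty}\ge k^{\sigma_\infty-\sigma}
\]
for all large powers $k$ of $2$, which is impossible. If instead $\db_bu=g$, the same argument applies with $b\Omega$ and $\varphi_k$ in place of $\Omega$ and $\Theta_k$. This proves (i).

For (ii), use \eqref{lim} to choose $m$ and $N$ with $\sigma_p>0$. Let
\[
g=\sum_k(\log k)^{-2}(r^{2n-2}/k)^{-1/p}g_k ,
\]
again summed over the large powers of $2$. By \eqref{gk} the series converges in $L^p(\Omega)$, and its sum is $\db$-closed. Suppose that $u\in L^p(\Omega)$ solves $\db u=g$. Then \eqref{pair}, \eqref{test} and H\"older's inequality give
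\[
\|u\|_{L^p}\gtrsim(\log k)^{-2}\,r\,(R/r)^{J+1-2q}\,(v_k/r^{2n-2})^{1/p}.
\]
Since $v_k/r^{2n-2}=(R/r)^{-2(J-q)}$, the right side equals $(\log k)^{-2}k^{\sigma_p}$, which tends to infinity. This contradiction proves (ii), and with it Theorem \ref{main}.\qed

\end{document}
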